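# Linear programming in bit complexity nearly linear in the precision

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interior point methods need a number of iterations proportional to the number $L$ of bits of accuracy, and they compute with $L$-bit numbers. Their bit complexity is therefore quadratic in $L$. The best such bound, due to Ghadiri, Peng and Vempala, is $\tilde O(n^{9/4}L^2)$ with current matrix multiplication exponents. We give a deterministic algorithm that uses $\tilde O(n^{9/4}L)$ bit operations, with no dependence on a condition number or an inner radius. We obtain the same bound for exact linear programming, for programs over three-dimensional second-order cones, and for $p$-norm regression.

## 1. Introduction

We study the linear program
$$\min\{c^\top x:\ A^\top x=b,\ x\ge 0\},\qquad A\in\mathbb R^{n\times d}.\tag{P}$$
*Time* means bit operations, and logarithms are binary. A *$k$-bit number* is an integer multiple of $2^{-k}$ of absolute value at most $2^k$. The notation $\tilde O$ hides factors subpolynomial in the dimension and polylogarithmic in the bit lengths. Let $\omega$ be the matrix multiplication exponent and $\alpha$ its dual exponent, and put
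$$\mathcal T(n)=n^\omega+n^{2.5-\alpha/2}+n^{2+1/6}.$$
The recent bounds $\omega\le 9/4$ [O1] and $\alpha\ge1/2$ [U] give $\mathcal T(n)=O(n^{9/4})$. We use them only to state numerical exponents.

### Previous results

Classical interior point methods perform $\mathrm{poly}(n)\cdot L$ operations on $O(L)$-bit numbers; see, for example, [Vai]. Cohen, Lee and Song [CLS] reduced the number of arithmetic operations to $\tilde O(\mathcal T(n)L)$, and van den Brand [vdB] made this deterministic. See also [JSWZ, So]. The best bound on bit operations that we know is the following.

**Theorem A** (Ghadiri, Peng, Vempala [GPV, Theorem 1.2 and its proof]). *Let $A$ have full column rank and condition number at most $\kappa$, and let $A,b,c$ have $(\log\kappa)$-bit entries. Suppose some feasible point has all coordinates at least $r$ and all feasible points have norm at most $R$, where $0<r\le1\le R$. For $0<\epsilon<1$, a deterministic algorithm finds $\hat x\ge0$ with $c^\top\hat x\le\mathrm{opt}+\epsilon$ and $\|A^\top\hat x-b\|\le\epsilon$ in time*
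$$\tilde O\Big(\mathcal T(n)\,\log\frac{\kappa R}{\epsilon r}\,\log\frac{R}{\epsilon r}\Big).$$

The same paper removes $\kappa$ at the cost of replacing $\mathcal T(n)$ by $n^{\omega+1/2}$, again with two logarithmic factors. It solves dense $p$-norm regression in time $\tilde O_p\big((n^\omega+n^{7/3}\log\frac1\epsilon)\log^{1.5}\frac\kappa\epsilon\,\log^2\frac1\epsilon\big)$.

Strongly polynomial algorithms for linear programming were announced in 2026 [O2, LTF]. The faster one uses $O(n^{50})$ arithmetic operations on numbers of polynomial length when $d=\Theta(n)$, so it does not give the bounds below.

### New results

**Theorem 1.** *Let $A,b,c$ have $\ell$-bit entries, let $R\ge1$ and $0<\epsilon<1$, and put $L=\ell+\log(2(n+d)R/\epsilon)$. A deterministic algorithm running in time*
$$\tilde O(\mathcal T(n+d)\cdot L)$$
*returns an $O(L)$-bit point $\hat x\ge0$ of norm $O((n+d)R)$ with the following property. If $x^*$ is any feasible point with $\|x^*\|\le R$, then*
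$$c^\top\hat x\le c^\top x^*+\epsilon\qquad\text{and}\qquad\|A^\top\hat x-b\|\le\epsilon .$$
*The same holds when $x$ ranges over positive semidefinite block-diagonal $n\times n$ matrices with blocks of order $1$ or $2$.*

Thus the product of two logarithms in Theorem A becomes a single logarithm, and the assumptions on rank, conditioning and inner radius disappear. A block of order 2 is a three-dimensional second-order cone.

**Theorem 2.** *Let $A,b,c$ be integral and $d\le n$. Let $\Delta\ge1$ be a given bound on the absolute values of the minors of $A$, let $U\ge1$ bound those of the entries of $b$ and $c$, and put $L=\log(2n\Delta U)$. In deterministic time $\tilde O(\mathcal T(n)L)$ one can decide whether (P) is infeasible, unbounded or solvable. In the last case one obtains exact optimal primal and dual solutions.*

**Theorem 3.** *Fix a rational $p\ge1$. Let $A,b$ have $\ell$-bit entries, and let $A$ have full column rank and condition number at most $\kappa$. Let $x^*$ minimize $\|x\|_p$ subject to $A^\top x=b$, and let $P_A$ be the orthogonal projector onto $\operatorname{im}A$. For $0<\epsilon<1$, in deterministic time $\tilde O_p(\mathcal T(n)(\ell+\log(\kappa/\epsilon)))$ one can find $\hat x$ with*
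$$\|\hat x\|_p^p\le(1+\epsilon)\|x^*\|_p^p,\qquad \|P_A(\hat x-x^*)\|\le\epsilon\|P_Ax^*\|.$$

In the following comparison, $L$ bounds all logarithmic parameters and $\tilde O$ is omitted. The second row uses Hadamard's bound $L=\tilde O(n\ell)$.

| Problem | From [GPV] | This paper |
|---|---|---|
| Approximate LP | $n^{9/4}L^2$ | $n^{9/4}L$ |
| LP with $\ell$-bit entries, at the accuracy needed for an exact solution | $n^{17/4}\ell^2$ | $n^{13/4}\ell$ |
| Dense $p$-norm regression | $n^{7/3}L^{4.5}$ | $n^{9/4}L$ |

These are bounds for general dense instances. Other methods can be faster on very sparse or very tall matrices. We do not improve the input-sparsity least-squares theorem of [GPV].

### The method

Rescale the program so that the current central point is the all-ones vector, and orthonormalize the constraints. The next $k$ halvings of the path parameter then depend only on the leading $O(k+\log n)$ bits of the data.

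To perform these halvings, we truncate the data and do the first $k/2$ recursively. We then rescale and do the remaining $k/2$ recursively. The cost satisfies
$$C(k)=2C(k/2)+\tilde O(nd^{\omega-1}k).$$
Each leaf of the recursion is one linear program with $O(\log n)$-bit data. We use Theorem A only there, where both of its logarithms are $O(\log n)$.

This recursion has the shape of the Lehmer–Knuth–Schönhage half-GCD algorithm [Sch], which was carried over to lattice reduction in [NSV]. Iterative refinement for linear programs [GS] also calls a low-precision solver, but it keeps the constraint matrix fixed. Here the matrix itself is rescaled and truncated at every level.

## 2. Setting and tools

Let $\mathbb E$ be the space of symmetric block-diagonal $n\times n$ matrices with a fixed pattern of blocks of order 1 or 2. We write its elements in lower case, and $\mathbf 1$ is the identity. The inner product is $\langle x,s\rangle=\operatorname{tr}(xs)$, and $\|x\|$ is the Frobenius norm. For linear programs all blocks have order 1, so $\mathbb E=\mathbb R^n$ with the coordinatewise product.

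A linear map $A:\mathbb R^d\to\mathbb E$ is stored as $d$ columns with at most $2n$ entries each. We write $A^\top$ for its adjoint, $\|A\|$ for its operator norm, and $P_A$ for the orthogonal projector onto its image. We call $B$ *well conditioned* if it is injective and its singular values lie in $[1/2,2]$. The singular value decomposition gives two facts:

- If $B$ is well conditioned, then $\|B^\top z\|$ and $\|P_Bz\|$ are within a factor 2 of each other.
- If $\|Q^\top Q-I\|\le\eta<1$, then $\|QQ^\top-P_Q\|\le\eta$.

Arithmetic and square roots to $k$ bits take time $\tilde O(k)$. The exact product of two $d\times d$ matrices with $k$-bit entries takes time $\tilde O(d^\omega k)$.

The first tool follows the recursive stability analysis of [DDH].

**Lemma 4.** *Let $K\ge4d$ be a power of two. Let $G$ be a symmetric $d\times d$ matrix with $O(\log K)$-bit entries and spectrum in $[1/K,K]$. In time $\tilde O(d^\omega\log K)$ one can compute a $d\times d$ matrix $T$ with $O(\log K)$-bit entries and $\|T^\top GT-I\|\le K^{-2}$.*

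*Proof.* We describe a procedure that achieves error $\eta\le K^{-2}$ whenever the spectrum of $G$ lies in $[1/(2K)+\eta,\,2K-\eta]$. For $d=1$ it takes an approximate inverse square root.

Otherwise split $G=\begin{pmatrix}G_1&E\\E^\top&G_2\end{pmatrix}$ into nearly equal blocks, and put $\eta'=\eta K^{-C}$ for a large absolute constant $C$. Then:

1. Compute $T_1$ for $G_1$ with error $\eta'$.
2. Put $Z=T_1T_1^\top E$, and round $G_2-E^\top Z$ within $\eta'$ to a symmetric matrix $\tilde S$.
3. Compute $T_2$ for $\tilde S$ with error $\eta'$.
4. Return $T=\begin{pmatrix}T_1&-ZT_2\\0&T_2\end{pmatrix}$, rounded within $\eta'$.

The exponents $O(1)$ below do not depend on $C$. Let $Z_*=G_1^{-1}E$ and $S=G_2-E^\top Z_*$. The spectra of $G_1$ and $S$ lie between the extreme eigenvalues of $G$.

The matrices $T_1^\top G_1T_1$ and $G_1^{1/2}T_1T_1^\top G_1^{1/2}$ have the same spectrum, so $\|T_1T_1^\top-G_1^{-1}\|\le2K\eta'$. Hence $\|Z-Z_*\|$ and $\|\tilde S-S\|$ are at most $K^{O(1)}\eta'$. For large $C$, both recursive calls therefore satisfy the spectral condition.

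With $Z_*$ in place of $Z$ and no final rounding, $T^\top GT$ would equal $\operatorname{diag}(T_1^\top G_1T_1,\,T_2^\top ST_2)$. All matrices involved have norm $K^{O(1)}$, so the actual error is at most $K^{O(1)}\eta'\le\eta$.

The recursion has depth $O(\log d)$, so all numbers have $O(\log(2d)\log K)$ bits. Each call makes $O(1)$ matrix products and two calls of half the size. This gives the time bound. ∎

A *small LP of size $m$* is a feasible program
$$\min\{g^\top z:\ Mz=h,\ Gz\le f,\ l\le z\le u\}$$
with at most $m$ variables, at most $m$ constraints, and $O(\log m)$-bit data. It comes with an $O(\log m)$-bit point $z^\circ\in[l,u]$ such that $Gz^\circ<f$. The point $z^\circ$ need not satisfy the equations.

**Lemma 5.** *Given a small LP and $\delta=m^{-O(1)}$, in time $\tilde O(\mathcal T(m))$ one can find an $O(\log m)$-bit point $z$ that satisfies all the inequalities exactly, with $\|Mz-h\|\le\delta$ and $g^\top z\le\mathrm{opt}+\delta$.*

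*Proof.* Shift the variables and add slacks. This gives a program $\min\{\hat g^\top x:\hat Mx=\hat h,\ x\ge0\}$ whose feasible points have norm $m^{O(1)}$. For a sufficiently large integer $K=m^{O(1)}$, consider
$$\min\ \hat g^\top x+\Lambda\mathbf 1^\top(v^++v^-)$$
over nonnegative $(x,v^+,v^-,\zeta)$ subject to
$$\hat Mx+v^+-v^-=\hat h,\qquad \mathbf 1^\top x+\mathbf 1^\top(v^++v^-)+\zeta=K .$$

This program has outer radius at most $K$ and a feasible point with all coordinates at least 1. Its optimum is at most the previous one. The coefficients of $(v^+,\zeta)$ form the matrix $\begin{pmatrix}I&0\\\mathbf 1^\top&1\end{pmatrix}$, whose inverse has norm $O(m)$. So the constraint matrix has full rank and condition number $m^{O(1)}$.

Let $\eta=m^{-O(1)}$ and $\Lambda=\lceil(2\|\hat g\|_\infty(K+1)+1)/\eta\rceil$. Theorem A solves the program to accuracy $\eta$ in time $\tilde O(\mathcal T(m))$. The objective guarantee forces $\mathbf 1^\top(v^++v^-)\le\eta$. We thus obtain a point $z$ with objective value at most $\mathrm{opt}+\eta$ that violates each constraint by at most $2\eta$.

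Round $z$ within $\eta$ and clip it to $[l,u]$. The slacks of $z^\circ$ are at least $m^{-O(1)}$. Taking a convex combination with a dyadic weight $m^{O(1)}\eta$ on $z^\circ$ therefore restores $Gz\le f$. These steps change $Mz$ and $g^\top z$ by at most $m^{O(1)}\eta$, with an exponent independent of $\eta$. It remains to choose $\eta$ small enough. ∎

## 3. Central points

Let $W=2^w$ be the least power of two that is at least $2^{17}n$. An *instance* is a pair $(A,c)$ with $A:\mathbb R^d\to\mathbb E$ injective and $c\in\mathbb E$. It represents the program
$$\min\{\langle c,x\rangle:\ A^\top(x-\mathbf 1)=0,\ x\succeq0\}.$$
We measure infeasibility by $\operatorname{res}_A(x)=\|P_A(x-\mathbf 1)\|$.

A point $x\succ0$ is **$(t,\theta)$-central** for $(A,c)$ if some $s\in c+\operatorname{im}A$ satisfies
$$2^{-\theta}t\,x^{-1}\preceq s\preceq2^\theta t\,x^{-1}.$$
Equivalently, the eigenvalues of $xs/t$ lie in $[2^{-\theta},2^\theta]$. We call $s$ a *witness*. Centrality does not require feasibility, and the algorithm never computes witnesses.

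The next lemma is a form of the near-monotonicity of the central path [VY].

**Lemma 6.** *Suppose $\mathbf 1$ is $(1,5)$-central. Let $x$ be $(t,5)$-central with witness $s$, where $t\le1$ and $\operatorname{res}_A(x)\le1/2$. Then*
$$\|x\|,\|s\|\le W,\qquad x,s\succeq(t/W)\mathbf 1 .$$

*Proof.* Let $s_0$ be a witness for $\mathbf 1$, and let $e=P_A(x-\mathbf 1)$. Then $x-\mathbf 1-e\in\ker A^\top$ is orthogonal to $s-s_0\in\operatorname{im}A$. Hence
$$\tfrac1{32}\operatorname{tr}x+\tfrac12\operatorname{tr}s\le\langle x,s_0\rangle+\langle\mathbf 1+e,s\rangle=\langle x,s\rangle+\langle\mathbf 1+e,s_0\rangle\le 32n+48n .$$
So $\operatorname{tr}x$ and $\operatorname{tr}s$ are at most $2560n\le W/32$. The lower bounds follow from $s\succeq(t/32)x^{-1}$ and $x\succeq(t/32)s^{-1}$. ∎

We also use the following **perturbation rule**. If $z\succeq\lambda\mathbf 1\succ0$ and $\|z'-z\|\le\eta\lambda$ with $\eta\le1/2$, then $2^{-2\eta}z\preceq z'\preceq2^{2\eta}z$. Such a change to a central point, or to its witness, therefore increases $\theta$ by at most $2\eta$.

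## 4. One long step from one small LP

**Lemma 7.** *Let $t=W^{-2}$. Let $(B,g)$ be an instance with $O(w)$-bit entries such that $B$ is well conditioned, $\|g\|\le W$, and $\mathbf 1$ is $(1,5)$-central. By solving one small LP of size $O(nw)$, one can find an $O(w)$-bit point $y$ that is $(t,3)$-central and has $\operatorname{res}_B(y)\le t^3$.*

*The small LP has $d$ equations. If all blocks have order 1, its only inequalities are bounds on the variables.*

*Proof.* **A coarse barrier.** Let $\phi$ be the piecewise linear interpolation of $-\log z$ at the powers of two. It is convex and decreasing, with slope $-2^{-k}$ on $[2^k,2^{k+1}]$. It satisfies
$$0\le\phi(z)+\log z\le0.1,\qquad \partial\phi(z)\subseteq[-2/z,\,-1/z].\tag{1}$$
The first bound is the inequality $0\le\log(1+z)-z\le0.1$ on $[0,1]$.

Define the *pivots* $\pi_1(x),\dots,\pi_n(x)$ of $x\succ0$ block by block. A block of order 1 is its own pivot. A block of order 2 has pivots $x_{11}$ and $x_{22}-x_{12}^2/x_{11}$. Pivots are smooth concave functions and lie between the extreme eigenvalues of $x$. Their gradients are positive semidefinite: that of a second pivot is $vv^\top$ with $v=(-x_{12}/x_{11},1)^\top$. Differentiating $\ln\det x=\sum_k\ln\pi_k(x)$ gives $x^{-1}=\sum_k\nabla\pi_k/\pi_k$.

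Put $\Phi(x)=\sum_k\phi(\pi_k(x))$. This function is convex. By (1) and the chain rule,
$$-q\in\partial\Phi(x)\quad\Longrightarrow\quad x^{-1}\preceq q\preceq2x^{-1}.\tag{2}$$

Consider $F(x)=\langle g,x\rangle/t+\Phi(x)$ on $\{x\succ0:B^\top(x-\mathbf 1)=0\}$. On this set, replacing $g$ by a witness $s_0\succ0$ for $\mathbf 1$ changes $F$ by a constant. Since $\Phi\ge-\log\det$, the sublevel sets of $F$ are compact, so $F$ has a minimizer $x_*$.

The optimality condition gives $s_*\in g+\operatorname{im}B$ with $-s_*/t\in\partial\Phi(x_*)$. By (2), $x_*$ is $(t,1)$-central with witness $s_*$. Lemma 6 gives
$$W^{-3}\mathbf 1\preceq x_*\preceq W\mathbf 1,\qquad\|s_*\|\le W.\tag{3}$$

**The small LP.** A *ladder* consists of variables $z_k\in[0,1]$ for $-4w\le k<w$. Its *value* is $W^{-4}+\sum_k2^kz_k$, which ranges over $[W^{-4},W]$. Its *price* is $4w-\sum_kz_k$. The price is at least $\phi(\text{value})$, with equality when the variables are filled in order of increasing $k$.

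We represent a block of order 1 by the value of a ladder.

For a block of order 2 we use a homogenized form of the sawtooth approximation of the parabola [Yar, BHH], in the spirit of [BN]. Put $M=W^4$ and $K=8w$. Take two ladders, with values $a$ and $e$, and variables $\beta\in[-W,W]$ and $\zeta_1,\dots,\zeta_K\in[0,W]$. With $\zeta_0=a/2+\beta/(2M)$, impose
$$\zeta_k\le2\zeta_{k-1},\qquad\zeta_k\le2a-2\zeta_{k-1}\qquad(1\le k\le K).\tag{4}$$
These inequalities are strict at $a=1$, $\beta=0$, $\zeta_k=1/2$, which supplies $z^\circ$. The block represented is
$$\begin{pmatrix}a&\beta\\\beta&e+\rho\end{pmatrix},\qquad\rho=M^2\Big(a-4\sum_{k=1}^K4^{-k}\zeta_k\Big).$$

We claim that (4) implies $\rho\ge\beta^2/a$. We also claim that if $|\beta|\le Ma$, then some feasible choice of the $\zeta_k$ gives $\rho\le\beta^2/a+W^{-7}$.

To see this, put $\chi_k=\zeta_k/a$. The constraints force $\chi_0,\dots,\chi_K\in[0,1]$. Let $h(z)=z(1-z)$ and $\tau(z)=\min(2z,2-2z)$. Then $4h(z)=\tau(z)+h(\tau(z))$, and $z+h(z)$ is increasing on $[0,1]$. So (4) gives
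$$\chi_k+h(\chi_k)\le4h(\chi_{k-1}),$$
with equality if $\chi_k=\tau(\chi_{k-1})$. Multiply by $4^{-k}$, sum over $k$, and use $4h(\chi_0)=1-\beta^2/(Ma)^2$. The result is
$$\rho\ge\beta^2/a+M^2a\,4^{1-K}h(\chi_K),$$
with equality if $\chi_k=\tau(\chi_{k-1})$ for all $k$. The last term lies in $[0,W^{-7}]$, which proves both claims.

The small LP minimizes $\langle g,x\rangle/t$ plus the sum of all prices, subject to (4) and $B^\top(x-\mathbf 1)=0$. Here $x$ is the represented matrix, an affine function of the variables.

Any point that satisfies the inequalities represents some $x\succ0$ whose pivots are at least the corresponding ladder values. Its objective value is therefore at least $F(x)$.

Conversely, by (3) and the second claim, $x_*$ can be represented with each $e$ at most $W^{-7}$ below the corresponding pivot. Since $\phi$ is $W^4$-Lipschitz on $[W^{-4},W]$, the LP optimum is at most $F(x_*)+nW^{-3}$.

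Lemma 5 with $\delta=t^4$ now yields $y\succ0$ with
$$\|B^\top(y-\mathbf 1)\|\le t^4,\qquad F(y)\le F(x_*)+nW^{-3}+t^4 .$$
In particular, $\operatorname{res}_B(y)\le2t^4\le t^3$.

**Centrality of $y$.** Write $s_*=g+B\lambda$, so that $\|\lambda\|\le4W$. Let $\Psi(x)=\langle s_*,x\rangle/t+\Phi(x)$. Then
$$\Psi(y)-\Psi(x_*)=F(y)-F(x_*)+\lambda^\top B^\top(y-\mathbf 1)/t\le nW^{-3}+t^4+4Wt^3\le0.1 .$$
The function $\Psi$ is a sum of functions $\Psi_i$ of the individual blocks. Since $0\in\partial\Psi(x_*)$, each block of $x_*$ minimizes its $\Psi_i$ over all positive definite blocks. Hence, for every block $i$,
$$\Psi_i(y_i)\le\Psi_i(x_{*,i})+0.1\le\Psi_i(t\,s_{*,i}^{-1})+0.1 .$$
Let $\mu_k$ be the one or two eigenvalues of $y_is_{*,i}/t$. By (1), the last display implies $\sum_k(\mu_k-\log\mu_k)\le2+0.2+0.1$. The function $\mu-\log\mu$ is positive, and it exceeds 3 outside $[1/8,8]$. So every $\mu_k$ lies in $[1/8,8]$, and $y$ is $(t,3)$-central with witness $s_*$. ∎

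## 5. The recursion

Put $t_0=W^{-2}$ and $t_j=t_{j-1}^2$. We repeatedly use $8Wt_j\le1$ and $4t_j\le2^{-j-1}$.

Call an instance $(A,c)$ **$j$-admissible** if, with $t=t_j$:

- its entries are multiples of $t^{28}$;
- the singular values of $A$ lie in $[t^2,t^{-2}]$, and $\|c\|\le t^{-2}$;
- the point $\mathbf 1$ is $(1,\,4+2^{-j-1})$-central.

**Procedure $\mathrm{Advance}_j(A,c)$.** Put $t=t_j$.

1. Apply Lemma 4 to $A^\top A$ with $K=t^{-4}$. Compute $Q=AT$ and $\bar c=c-QQ^\top c$ exactly. Round their entries to multiples of $t^5$, obtaining $B$ and $g$.
2. If $j=0$, obtain $y$ from Lemma 7. Otherwise compute
$$u=\mathrm{Advance}_{j-1}(B,g),\qquad v=\mathrm{Advance}_{j-1}(\mathcal UB,\ \mathcal Ug/t_{j-1}),\qquad y=uv^2u,$$
where $\mathcal U:\mathbb E\to\mathbb E$ is the map $z\mapsto uzu$.
3. Compute $x'=y-QQ^\top(y-\mathbf 1)$ exactly. Return an element of $\mathbb E$ whose entries are multiples of $t^9$ and lie within $t^9$ of those of $\sqrt{x'}$.

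The procedure returns a square root of the new point so that the rescaling $\mathcal U$ can be applied exactly.

**Proposition 8.** *Let $(A,c)$ be $j$-admissible, and let $x$ be the square of the output of $\mathrm{Advance}_j(A,c)$. Then*
$$x\text{ is }(t_j,\ 4-2^{-j-1})\text{-central for }(A,c),\qquad\operatorname{res}_A(x)\le t_j^8 .$$
*The call solves $2^j$ small LPs of the kind in Lemma 7. All its other work takes time $\tilde O(nd^{\omega-1}\log(1/t_j))$.*

*Proof.* We use induction on $j$ and write $t=t_j$.

**Step 1: truncation.** We have $\|Q^\top Q-I\|\le t^8$, $\operatorname{im}Q=\operatorname{im}A$, and $\bar c+\operatorname{im}Q=c+\operatorname{im}A$.

Let $s_0$ be a witness for $\mathbf 1$. Then $(I-P_A)c=(I-P_A)s_0$ has norm at most $32\sqrt n$. Hence $\|\bar c\|\le32\sqrt n+t^8\|c\|\le32\sqrt n+1$. Since $d\le2n$, rounding gives
$$\|B-Q\|\le t^4,\qquad\|g-\bar c\|\le t^4 .$$
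So $Q$ and $B$ are well conditioned, and $\|\bar c\|,\|g\|\le W$.

Suppose one of the points $\bar c+Q\lambda$ and $g+B\lambda$ has norm at most $W$. Then $\|\lambda\|\le4W$, and the two points differ by at most $(4W+1)t^4\le t^3$. This proves:

> (∗) Every point of norm at most $W$ in one of the affine spaces $c+\operatorname{im}A$ and $g+\operatorname{im}B$ is within distance $t^3$ of the other.

Apply (∗) to $s_0\succeq\mathbf 1/32$, and use the perturbation rule with $\eta=t$. It follows that $\mathbf 1$ is $(1,\,4+2^{-j})$-central for $(B,g)$.

**Step 2: the two halves.** We claim that
$$y\text{ is }(t,\ 4-2^{-j})\text{-central for }(B,g),\qquad\operatorname{res}_B(y)\le t^3.\tag{5}$$
For $j=0$ this is Lemma 7. Let $j\ge1$ and put $t'=t_{j-1}=\sqrt t$.

By Step 1, $(B,g)$ is $(j-1)$-admissible. By induction, $u^2$ is $(t',4)$-central for $(B,g)$ with some witness $s_1$, and $\operatorname{res}_B(u^2)\le t^4$. By Lemma 6, the eigenvalues of $u^2$ lie in $[t'/W,W]$. The map $\mathcal U$ is self-adjoint, and each of its eigenvalues is a product of two eigenvalues of $u$. So its singular values also lie in $[t'/W,W]$.

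The instance $(A',c')=(\mathcal UB,\ \mathcal Ug/t')$ is $(j-1)$-admissible, because:

- its entries are multiples of $(t')^{18}t^5=(t')^{28}$;
- the singular values of $A'$ lie in $[t'/(2W),2W]$, and $\|c'\|\le W^2/t'\le(t')^{-2}$;
- the point $us_1u/t'\in c'+\operatorname{im}A'$ has eigenvalues in $[2^{-4},2^4]$.

By induction, $v^2$ is $(t',\,4-2^{-j})$-central for $(A',c')$ with some witness $s_2$. Put $s=t'u^{-1}s_2u^{-1}$, which lies in $g+\operatorname{im}B$. Multiply the inequalities for $s_2$ by $u^{-1}$ on both sides and by $t'$. Since $(t')^2u^{-1}v^{-2}u^{-1}=t\,y^{-1}$, this shows that $y$ is $(t,\,4-2^{-j})$-central with witness $s$.

Induction also gives $v^2-\mathbf 1=k+e$ with $B^\top\mathcal Uk=0$ and $\|e\|\le t^4$. Then
$$y-\mathbf 1=(u^2-\mathbf 1)+\mathcal Uk+\mathcal Ue,$$
so $\operatorname{res}_B(y)\le(1+W)t^4\le t^3$. This proves (5).

**Step 3: return to the untruncated instance.** Let $s$ be a witness in (5). Lemma 6 for $(B,g)$ gives $\|y\|,\|s\|\le W$ and $y,s\succeq(t/W)\mathbf 1$. Therefore
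$$\|Q^\top(y-\mathbf 1)\|\le\|B^\top(y-\mathbf 1)\|+t^4\|y-\mathbf 1\|\le2t^3+2Wt^4\le3t^3 .$$
So $\|x'-y\|\le6t^3$, and in particular $t^2\mathbf 1\preceq x'\preceq 2W\mathbf 1$. The output differs from $\sqrt{x'}$ by at most $\sqrt{2n}\,t^9$ in norm. Hence
$$\|x-x'\|\le Wt^9\le t^8/2,\qquad \|x-y\|\le7t^3 .$$

By (∗), some $s'\in c+\operatorname{im}A$ has $\|s'-s\|\le t^3$. Since $7t^3\le t\cdot(t/W)$, the perturbation rule applies with $\eta=t$ both to the change from $y$ to $x$ and to the change from $s$ to $s'$. So $x$ is $(t,\theta)$-central for $(A,c)$ with
$$\theta=4-2^{-j}+4t\le4-2^{-j-1}.$$

For the residual, note that
$$P_A(x'-\mathbf 1)=(P_A-QQ^\top)P_A(y-\mathbf 1)$$
has norm at most $t^8\cdot6t^3$. Thus $\operatorname{res}_A(x)\le6t^{11}+t^8/2\le t^8$.

**Cost.** Put $k_i=\log(1/t_i)=2^{i+1}w$. Apart from its recursive calls or its small LP, a call at level $i$ does the following on $O(k_i)$-bit inputs:

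- one application of Lemma 4;
- the products $A^\top A$ and $AT$;
- $O(nd)$ further arithmetic operations;
- $O(n)$ square roots of blocks of order at most 2.

This takes time $\tilde O(nd^{\omega-1}k_i)$. There are $2^{j-i}$ calls at level $i$, and $2^{j-i}k_i=k_j$. Summing over the $j+1\le\log k_j$ levels gives the bound. ∎

## 6. Proof of Theorem 1

We treat the program $\min\{\langle c,x\rangle:A^\top x=b,\ x\succeq0\}$ over $\mathbb E$, with $A$ arbitrary. Round $R$ up to a power of two. Put $N=n+1+2d$, and define $W$ and $t_j$ from $N$ in place of $n$.

Let $\beta=b-RA^\top\mathbf 1$. Choose powers of two $H$ and $\gamma$, within constant factors of equality, such that
$$H\ge2+2\|\beta\|_\infty,\qquad\gamma\le\frac{\epsilon}{16HRW(1+\|c\|)} .$$

The auxiliary program has variables $(\xi,\xi_0,v^+,v^-)\in\mathbb E\times\mathbb R\times\mathbb R^d\times\mathbb R^d$, regarded as one block-diagonal matrix of order $N$. Its objective is $\bar c=(\gamma Rc,\,0,\,\mathbf 1,\,\mathbf 1)$. Its equations are
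$$RA^\top\xi+(HI+\operatorname{diag}\beta)v^+-Hv^-=b,\qquad\operatorname{tr}\xi+\xi_0=n+1 .$$

Let $\bar A$ be the constraint map. The identity satisfies the equations, so $(\bar A,\bar c)$ represents this program. The coefficients of $\xi_0$ and $v^-$ show that $\bar A$ is injective with singular values at least 1. Adding the column of the trace equation to $\bar c$ gives $(\mathbf 1+\gamma Rc,\,1,\,\mathbf 1,\,\mathbf 1)$, so the identity is $(1,1)$-central. Also $\|\bar c\|\le W$.

Take the least $J$ such that, for $t=t_J$, all entries of $(\bar A,\bar c)$ are multiples of $t$ and
$$17Nt\le\gamma\epsilon,\qquad4\|\bar A\|_F\,t\le\epsilon .$$
Then $\log(1/t)=O(L)$, and $(\bar A,\bar c)$ is $J$-admissible. Let $\bar x=(\xi,\xi_0,v^+,v^-)$ be the square of the output of $\mathrm{Advance}_J(\bar A,\bar c)$. Return $\hat x=R\xi$. It is positive definite, and $\|\hat x\|\le RW$ by Lemma 6.

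Now let $x^*$ be feasible with $\|x^*\|\le R$. Then
$$\bar z=(x^*/R,\ n+1-\operatorname{tr}x^*/R,\ 0,\ 0)$$
is feasible for the auxiliary program. Let $s$ be a witness for $\bar x$, and let $e=P_{\bar A}(\bar x-\mathbf 1)$. Since $\bar x-e-\bar z\in\ker\bar A^\top$ and $\langle s,\bar z\rangle\ge0$,
$$\langle\bar c,\bar x-\bar z\rangle=\langle s,\bar x-e-\bar z\rangle+\langle\bar c,e\rangle\le16Nt+2Wt^8\le\gamma\epsilon .$$
Written out, this says
$$\gamma\langle c,\hat x-x^*\rangle+\|v^+\|_1+\|v^-\|_1\le\gamma\epsilon .$$
It follows that $\langle c,\hat x\rangle\le\langle c,x^*\rangle+\epsilon$. It also follows that
$$\|v^+\|_1+\|v^-\|_1\le\gamma(\epsilon+2RW\|c\|)\le\epsilon/(8H).$$
Consequently
$$\|A^\top\hat x-b\|\le2H(\|v^+\|_1+\|v^-\|_1)+\|\bar A\|t^8\le\epsilon .$$

The algorithm solves $2^J=O(L/\log N)$ small LPs of size $O(N\log N)$. Its other work takes time $\tilde O(N(d+1)^{\omega-1}L)$. By Lemma 5, the total is $\tilde O(\mathcal T(N)L)$. ∎

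**Remark.** For linear programs with $d\le n$, the proof is a black-box reduction. It makes $O(L/\log n)$ calls to a solver for box-constrained LPs with $O(n\log n)$ variables, $d+1$ equations, $O(\log n)$-bit data and accuracy $n^{-O(1)}$. The overhead is $\tilde O(nd^{\omega-1}L)$. Any faster solver for that low-precision problem can replace Theorem A.

## 7. Exact solutions: proof of Theorem 2

We identify the support of a relative interior point with one LP, as in [FRT], and then correct the approximate solution exactly.

**Lemma 9.** *Let $M$ be an integer matrix with at most $m$ rows and at most $m$ columns, and let $h$ be an integer vector. Let $\Gamma\ge\max(m,2)$ be a power of two that bounds all minors of $[M\ h]$ in absolute value. In deterministic time $\tilde O(\mathcal T(m)\log\Gamma)$ one can find a rational point of $\mathcal F=\{z\ge0:Mz=h\}$, or decide that $\mathcal F$ is empty.*

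*Proof.* First assume $\mathcal F\ne\emptyset$. Let $J$ be the set of coordinates that are not identically zero on $\mathcal F$. Put $\tau=\Gamma^{-2}$ and $\epsilon=\Gamma^{-12}$.

By Cramer's rule, the nonzero coordinates of the vertices of $\mathcal F$ lie in $[1/\Gamma,\Gamma]$. The same holds for suitably scaled extreme rays. For each $i\in J$, some vertex, or some vertex plus a ray, has $i$-th coordinate at least $1/\Gamma$. Averaging these points gives a point of $\mathcal F$ with all coordinates at most $2\Gamma$ and all coordinates in $J$ at least $\tau$.

Hence the program
$$\max\Big\{\sum_iu_i:\ M(u+v)=h,\ \ u+u'=\tau\mathbf 1,\ \ u,u',v\ge0\Big\}$$
has a feasible point of norm at most $6\Gamma^2$ and value $\tau|J|$. Apply Theorem 1 with accuracy $\epsilon$, and put $z=u+v\ge0$. Then
$$\|Mz-h\|\le\epsilon,\qquad u_i\le\tau+\epsilon,\qquad \sum_iu_i\ge\tau|J|-\epsilon .$$

Let $i\notin J$. By LP duality there is $y$ with $M^\top y\ge e_i$ and $h^\top y=0$. Choose $y$ as a basic solution on a minimal optimal face, so that $\|y\|_\infty\le\Gamma$. Then
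$$u_i\le z_i\le y^\top(Mz-h)\le\Gamma^2\epsilon .$$
For $i\in J$, the bounds on $u$ now give $z_i\ge u_i\ge\tau-\Gamma^3\epsilon$. So we can read off $J=\{i:z_i\ge\tau/2\}$.

Set the coordinates outside $J$ to zero. The residual $\rho=h-M_Jz_J$ lies in $\operatorname{im}M_J$, and $\|\rho\|_\infty\le\Gamma^5\epsilon$. Let $M_{I,K}$ be a nonsingular submatrix of $M_J$ of maximum order, and add $M_{I,K}^{-1}\rho_I$ to $z_K$. Because $\rho\in\operatorname{im}M_J$, all equations now hold exactly. Each coordinate changes by at most $\Gamma^7\epsilon<\tau/2$, so the result lies in $\mathcal F$.

It remains to bound the cost of this linear algebra. A nonzero minor has at most $\log\Gamma$ prime factors. So one of the first $\log\Gamma+1$ primes preserves the rank of $M_J$. We compute a nonsingular submatrix of maximum order modulo each of these primes and keep the largest.

By Cramer's rule, the correction has numerators and a common denominator of $O(\log\Gamma)$ bits. We recover them by Chinese remaindering from $O(\log\Gamma)$ small primes that do not divide $\det M_{I,K}$. Each prime costs $\tilde O(m^\omega)$ [IMH], and all reductions and reconstructions cost $\tilde O(m^2\log\Gamma)$ [GG].

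In general, run this procedure within its time bound and test the output exactly for membership in $\mathcal F$. The test succeeds if and only if $\mathcal F\neq\emptyset$. ∎

To prove Theorem 2, first apply Lemma 9 to $\{x\ge0:A^\top x=b\}$. If this set is nonempty, apply the lemma to
$$A^\top x=b,\quad A(y^+-y^-)+s=c,\quad c^\top x-b^\top(y^+-y^-)=0,\quad x,y^\pm,s\ge0 .$$
By duality, a solution is an optimal primal–dual pair, and there is no solution exactly when (P) is unbounded.

Without the last equation, the coefficient matrix is block diagonal with blocks $A^\top$ and $[A\ \ {-A}\ \ I]$. Its minors are at most $\Delta^2$ in absolute value. Expanding along the last equation and the right-hand side shows that we may take $\Gamma=O(n^2U^2\Delta^2)=2^{O(L)}$. ∎

## 8. Regression: proof of Theorem 3

Constants in this section depend on $p$. We may assume $b\neq0$. Put $\Lambda=2^{\ell+1}n\kappa/\epsilon$. The norm of $b$ and the singular values of $A$ lie in $[1/\Lambda,\Lambda]$. So $\|P_Ax^*\|$ and $\|x^*\|_p$ lie in $[\Lambda^{-3},\Lambda^3]$. It therefore suffices to find $\hat x$ with
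$$\|A^\top\hat x-b\|\le\eta,\qquad\|\hat x\|_p^p\le\|x^*\|_p^p+(n+1)\eta\tag{6}$$
for a sufficiently small $\eta=\Lambda^{-O(1)}$.

We use the standard second-order cone representation of rational powers. Write $p=\mu/\nu$ with positive integers $\mu\ge\nu$, and fix a power of two $m\ge\max(\mu,2)$.

For each $i$, take nonnegative variables $x_i^+,x_i^-,y_i$, and write $z_i=x_i^++x_i^-$. Take a complete binary tree with $m$ leaves. Label $\nu$ leaves by $y_i$, label $\mu-\nu$ leaves by $1$, and label the other $m-\mu$ leaves by $z_i$. Label the root by $z_i$ and the remaining nodes by new nonnegative variables.

For each internal node, with label $a$ and child labels $a',a''$, add a positive semidefinite block of order 2. Constrain it by three equations to equal $\begin{pmatrix}a'&a\\a&a''\end{pmatrix}$. These constraints can be met exactly when $z_i^m\le y_i^\nu z_i^{m-\mu}$, that is, when $z_i^p\le y_i$.

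Minimize $\sum_iy_i$ subject to these constraints and $A^\top(x^+-x^-)=b$. This program has size $O(n)$, optimum $\|x^*\|_p^p$, and an optimal solution of norm $\Lambda^{O(1)}$. Apply Theorem 1 with accuracy $\delta$.

The output has norm $\Lambda^{O(1)}$, independently of $\delta$. Each internal node therefore satisfies $a^2\le a'a''+\Lambda^{O(1)}\delta$. Induction up the tree, which has constant depth, gives
$$z_i^m\le y_i^\nu z_i^{m-\mu}+\Lambda^{O(1)}\delta .$$
Choose $\delta=\Lambda^{-O(1)}\le\eta$ so that the last term is at most $\eta^m$.

If $z_i\ge\eta$, dividing by $z_i^{m-\mu}$ gives $z_i^\mu\le y_i^\nu+\eta^\mu\le(y_i+\eta)^\nu$. If $z_i<\eta$, then $z_i^p\le\eta$. In both cases $z_i^p\le y_i+\eta$. Hence $\hat x=x^+-x^-$ satisfies (6). The running time is $\tilde O(\mathcal T(n)\log\Lambda)$. ∎

## References

- [BHH] B. Beach, R. Hildebrand, J. Huchette. Compact mixed-integer programming relaxations in quadratic optimization. arXiv:2011.08823.
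- [BN] A. Ben-Tal, A. Nemirovski. On polyhedral approximations of the second-order cone. *Math. Oper. Res.* 26, 2001.
- [CLS] M. B. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
- [DDH] J. Demmel, I. Dumitriu, O. Holtz. Fast linear algebra is stable. *Numer. Math.* 108, 2007.
- [FRT] R. Freund, R. Roundy, M. Todd. Identifying the set of always-active constraints in a system of linear inequalities by a single linear program. MIT Sloan working paper, 1985.
- [GG] J. von zur Gathen, J. Gerhard. *Modern Computer Algebra*. Cambridge University Press.
- [GPV] M. Ghadiri, R. Peng, S. Vempala. The bit complexity of efficient continuous optimization. FOCS 2023; arXiv:2304.02124.
- [GS] A. Gleixner, D. Steffy. Linear programming using limited-precision oracles. arXiv:1912.12820.
- [IMH] O. Ibarra, S. Moran, R. Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. *J. Algorithms* 3, 1982.
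- [JSWZ] S. Jiang, Z. Song, O. Weinstein, H. Zhang. A faster algorithm for solving general LPs. STOC 2021.
- [LTF] Y. Li, J. Tang, C. Fang. Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390.
- [NSV] A. Novocin, D. Stehlé, G. Villard. An LLL-reduction algorithm with quasi-linear time complexity. STOC 2011.
- [O1] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
- [O2] OpenAI. Strongly polynomial linear programming. Preprint, 2026.
- [Sch] A. Schönhage. Schnelle Berechnung von Kettenbruchentwicklungen. *Acta Informatica* 1, 1971.
- [So] Z. Song. Solving linear programs in the matrix multiplication time. arXiv:2611.07980.
- [U] P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.
- [Vai] P. Vaidya. An algorithm for linear programming which requires $O(((m+n)n^2+(m+n)^{1.5}n)L)$ arithmetic operations. *Math. Program.* 47, 1990.
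- [vdB] J. van den Brand. A deterministic linear program solver in current matrix multiplication time. SODA 2020.
- [VY] S. Vavasis, Y. Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. *Math. Program.* 74, 1996.
- [Yar] D. Yarotsky. Error bounds for approximations with deep ReLU networks. *Neural Networks* 94, 2017.
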